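# Hereditary Discrepancy Minimization in Nearly Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given any real $m\times n$ matrix $A$, we find a coloring $x\in\{\pm1\}^n$ with $\|Ax\|_\infty=O(\sqrt{\log m\log n})\cdot\operatorname{herdisc}(A)$ in time $\tilde O(\operatorname{nnz}(A)+m+n)$. This is the guarantee of Bansal's semidefinite programming algorithm, in a running time that is optimal up to logarithmic factors. Earlier fast algorithms, due to Larsen and to Deng, Li, Song and Weinstein, take $\tilde O(mn^2+n^3)$ and $\tilde O(\operatorname{nnz}(A)+n^{2.53})$ time and lose a factor $\log n\log^{3/2}m$. We also approximate the $\gamma_2$ norm and the nuclear norm of any sparse matrix within $1+\varepsilon$ in nearly linear time. As a result, the best known approximation of hereditary discrepancy itself is computable in nearly linear time. The main tool is a solver for sparse ridge regression whose cost depends on the sum of the singular values.

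## 1. Introduction

The discrepancy of $A\in\mathbb R^{m\times n}$ is $\min_{x\in\{\pm1\}^n}\|Ax\|_\infty$. Its hereditary discrepancy $\operatorname{herdisc}(A)$ is the largest discrepancy of a submatrix formed by a subset of the columns. Bansal [B] showed how to find, in polynomial time, a coloring whose discrepancy is within a logarithmic factor of $\operatorname{herdisc}(A)$. Larsen [L] began the study of how fast this can be done.

| Algorithm | Discrepancy divided by $\operatorname{herdisc}(A)$ | Time |
|---|---|---|
| Bansal [B]; Jiang and Reis [JR] | $O(\sqrt{\log m\log n})$ | polynomial |
| Dadush, Nikolov, Talwar, Tomczak-Jaegermann [DNTT] | $O(\log n)$ | polynomial |
| Larsen [L] | $O(\log n\log^{3/2}m)$ | $\tilde O(mn^2+n^3)$ |
| Deng, Li, Song, Weinstein [DLSW] | $O(\log n\log^{3/2}m)$ | $\tilde O(\operatorname{nnz}(A)+n^{2.53})$ |
| **This paper** | $O(\sqrt{\log m\log n})$ | $\tilde O(\operatorname{nnz}(A)+m+n)$ |

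Deng et al. ask whether input-sparsity time is possible for general real matrices, and they achieve it for very tall ones. They also describe variants based on linear programming, including one that runs in about matrix multiplication time. None of these is known to be nearly linear for square matrices, even dense ones.

Nearly linear time algorithms were known with guarantees in terms of the largest entry [JSS, JRT] or the largest column norm [ALS, AA]. Such guarantees can exceed $\operatorname{herdisc}(A)$ by a factor $\sqrt n$, as they do for the triangular all-ones matrix.

### Results

Write $N=\operatorname{nnz}(A)+m+n$ and $r=\min(m,n)$, and assume $A\ne0$. Let
$$D_k=\max_{1\le |I|=|J|\le k}|\det A_{I,J}|^{1/|I|},\qquad D=D_r .$$
Lovász, Spencer and Vesztergombi [LSV] proved that $D\le2\operatorname{herdisc}(A)$.

**Theorem 1.** There is a randomized algorithm that, given $A\in\mathbb R^{m\times n}$ and $x^0\in[-1,1]^n$, runs in time $\tilde O(N)$ and with high probability returns $x\in\{\pm1\}^n$ satisfying both
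$$\|A(x-x^0)\|_\infty=O\big(\sqrt{\log(2m)\log(2r)}\;D\big)\tag{a}$$
and
$$\|A(x-x^0)\|_\infty=O\Big(\sum_{k\in\{1,2,4,\dots\},\ k<2r}D_k\sqrt{\log(2+m/k)}\Big).\tag{b}$$

Taking $x^0=0$ in (a) gives the last row of the table. For $m\le\operatorname{poly}(n)$, this matches the best ratio known for any polynomial-time algorithm. For superpolynomial $m$, the ratio of [DNTT] remains better.

Bound (b) sharpens Larsen's scale-by-scale bound, in which the logarithm has exponent $3/2$. If $|a_{ij}|\le1$, Hadamard's inequality gives $D_k\le\sqrt k$, and (b) becomes Spencer's bound $O(\sqrt{r\log(2+m/r)})$. So the nearly linear time version of Spencer's theorem [JSS] is a special case.

The second result concerns estimating $\operatorname{herdisc}(A)$. Let $\gamma_2(A)$ be the minimum, over factorizations $A=A_1A_2$, of the largest row norm of $A_1$ times the largest column norm of $A_2$. Matoušek, Nikolov and Talwar [MNT] proved
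$$\Omega\big(\gamma_2(A)/\log 2r\big)\le\operatorname{herdisc}(A)\le O\big(\gamma_2(A)\sqrt{\log 2m}\big).$$
Computing $\gamma_2$ by semidefinite programming gives the best known polynomial-time approximation of $\operatorname{herdisc}(A)$. Let $\|A\|_*$ denote the nuclear norm, the sum of the singular values.

**Theorem 2.** Both $\gamma_2(A)$ and $\|A\|_*$ can be approximated within a factor $1+\varepsilon$, with high probability, in time $N\cdot\operatorname{poly}(\log N,1/\varepsilon)$. Hence $\operatorname{herdisc}(A)$ can be approximated within $O(\log(2r)\sqrt{\log 2m})$ in time $\tilde O(N)$.

For the nuclear norm, the best previous bound was $\tilde O((\operatorname{nnz}(A)+n^2)\operatorname{poly}(1/\varepsilon))$, due to Dereziński and Sidford [DS] and following Musco et al. [MNSUW].

Both theorems rest on a linear system solver. Let $B$ have columns $b_j$ and singular values $\sigma_i$. For $t>0$ define
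$$\tau_j(t)=b_j^\top(BB^\top+t^2I)^{-1}b_j,\qquad d_t(B)=\sum_j\tau_j(t)=\sum_i\frac{\sigma_i^2}{\sigma_i^2+t^2}.$$
These are the ridge leverage scores and the effective dimension. Put
$$\chi(B)=\sup_{t\ge1}\ t\sum_j\operatorname{nnz}(b_j)\,\tau_j(t).$$

**Theorem 3.** Let $B\in\mathbb R^{m\times n}$, let $N\ge\operatorname{nnz}(B)+m+n$, and let $0<\varepsilon<1/2$. There is an algorithm that, with probability at least $1-\varepsilon$, builds a symmetric linear operator $R$ with
$$(1-\varepsilon)(I+B^\top B)^{-1}\preceq R\preceq(I+B^\top B)^{-1},$$
such that building $R$ and applying it to a vector each take time
$$(N+\chi(B))\cdot\operatorname{polylog}\big(N(1+\|B\|_F)/\varepsilon\big).$$

If every column has at most $s$ nonzeros, then $\chi(B)\le s\|B\|_*/2$.

### Ideas and credits

A hereditary bound forces the effective dimension $d_t$ of every rescaling of $A$ to decay like $1/t$ (Lemma 4). The proof refines the Cauchy–Binet arguments of [M, JR]. At scale $t$, a sample containing about a $1/t$ fraction of the nonzeros then represents the matrix.

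A recursive solver must visit scale $t$ about $t$ times. The two effects cancel exactly, so we cannot afford to lose a constant factor per level. We make exactly two recursive calls per level and show that the condition number grows only additively. This recursion is the algebraic multilevel iteration of Axelsson and Vassilevski [AV] at its critical parameter. Chains of regularized approximations appear in [KLMMS, DS], ridge leverage sampling in [CMM], and the estimation of scores by random projection in [SS].

With this solver, an iteration from the computation of John ellipsoids [CCLY] replaces Bansal's semidefinite program. The coloring walk needs only polylogarithmically many steps, because it slows down near the faces of the cube, like the polarizing walk of [CHHL]. Part (b) also uses a soft version of the row freezing of Lovett and Meka [LM].

**Model.** As in [L], we count arithmetic operations on real numbers, including comparisons, square roots, and Gaussian and uniform samples. The notation $\tilde O$ hides powers of $\log N$, which we have not optimized. "With high probability" means with probability $1-N^{-c}$ for any prescribed constant $c$.

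## 2. Preliminaries

Let $B_J$ consist of the columns of $B$ indexed by $J$. Since $B_JB_J^\top\preceq BB^\top$ and $\sigma^2/(\sigma^2+t^2)\le\sigma/(2t)$,
$$\sum_{j\in J}\tau_j(t)\le d_t(B_J)\le\frac{\|B_J\|_*}{2t}.\tag{1}$$
Every score is at most 1, and $d_t(B)=d_t(B^\top)$. Applying (1) to $B^\top$ therefore shows that
$$\text{deleting $f$ rows of $B$ decreases $d_t(B)$ by at most $f$.}\tag{2}$$

We use two standard probabilistic facts.

*Variance estimation.* The mean square of $O(\varepsilon^{-2}\log(1/p))$ independent copies of a centered Gaussian is within a factor $1\pm\varepsilon$ of its variance, with probability at least $1-p$.

*Matrix Chernoff bound* [T]. Let $X_j$ be independent $m\times m$ matrices with $0\preceq X_j\preceq\zeta I$ and $\mathbb E\sum X_j=I$. For $0<\varepsilon<1$, all eigenvalues of $\sum X_j$ lie in $[1-\varepsilon,1+\varepsilon]$, except with probability at most $2me^{-\varepsilon^2/(3\zeta)}$. Deterministic summands need no norm bound, since they can be split into small pieces.

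**Lemma 4.** Let $B=\operatorname{diag}(\alpha)\,A\operatorname{diag}(\beta)$. For every integer $k\ge1$ and every $t>0$,
$$\min\{d_t(B),k\}\le 2e\,\|\alpha\|_2\|\beta\|_2D_k/t .$$

*Proof.* By scaling, assume $t=1$. Put $d=d_1(B)$ and $\theta=\|\alpha\|_2\|\beta\|_2D_k$. Let $e_h$ be the $h$-th elementary symmetric polynomial. For $h\le k$, the Cauchy–Binet formula gives
$$e_h(\sigma_1^2,\sigma_2^2,\dots)=\sum_{|I|=|J|=h}\det(A_{I,J})^2\prod_{i\in I}\alpha_i^2\prod_{j\in J}\beta_j^2\le\frac{\theta^{2h}}{(h!)^2}.$$
If $d<1$, the case $h=1$ gives $d\le\sqrt d\le\theta$.

Otherwise let $h=\min\{\lfloor d\rfloor,k\}$ and $y_i=\sigma_i^2/(1+\sigma_i^2)$. The $y_i$ lie in $[0,1]$ and sum to $d$. Summing over ordered tuples of distinct indices, one index at a time, gives
$$h!\,e_h(y)\ge d(d-1)\cdots(d-h+1)\ge h!.$$
Since $y_i\le\sigma_i^2$, it follows that $1\le\theta^{2h}/(h!)^2\le(e\theta/h)^{2h}$. Thus $\min\{d,k\}\le2h\le2e\theta$. ∎

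## 3. The solver: proof of Theorem 3

In this section, $\tilde O$ hides the polylogarithmic factor in Theorem 3. Let $L$ be the least positive integer with $4^{-L}\|B\|_F^2\le1/(4L)$, so that $L=O(\log(2+\|B\|_F))$. Put
$$\mu=1+\frac1{4L},\qquad M_l=I+4^{-l}BB^\top\quad(0\le l\le L).$$
Then $M_{l+1}\preceq M_l\preceq4M_{l+1}$ and $\tau_j(2^l)=4^{-l}b_j^\top M_l^{-1}b_j$.

For $l=L,L-1,\dots,0$, we construct a matrix $\widetilde M_l$ and a symmetric operator $Z_l$. The matrix $\widetilde M_l$ is the identity plus a nonnegative combination of the $b_jb_j^\top$ for a sample of columns. Let $N_l$ be the total number of nonzeros in those columns. We maintain
$$\mu^{-1}M_l\preceq\widetilde M_l\preceq\mu M_l,\qquad N_l=\tilde O\big(2^{-l}\chi(B)\big),\tag{3}$$
$$\kappa_l^{-1}\widetilde M_l^{-1}\preceq Z_l\preceq\widetilde M_l^{-1},\qquad 1\le\kappa_l\le e(L+1).\tag{4}$$
At level $L$, take $\widetilde M_L=Z_L=I$ and $\kappa_L=1$. The choice of $L$ ensures (3).

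### Step 1: defining $Z_l$ from $Z_{l+1}$ and $\widetilde M_l$

By (3), $\mu^{-2}\widetilde M_{l+1}\preceq\widetilde M_l\preceq4\mu^2\widetilde M_{l+1}$. Set
$$\beta=\frac1{4\mu^4\kappa_{l+1}},\qquad Y=\frac{Z_{l+1}}{4\mu^2(1+\beta)},\qquad Z_l=4Y\big(I-\widetilde M_lY\big).$$
The operator $Z_l$ is symmetric. By (4) at level $l+1$, the eigenvalues of $\widetilde M_l^{1/2}Y\widetilde M_l^{1/2}$ lie in $[\frac\beta{1+\beta},\frac1{1+\beta}]$. The map $u\mapsto4u(1-u)$ sends this interval into $[\frac{4\beta}{(1+\beta)^2},1]$. So the matrix inequalities in (4) hold with
$$\kappa_l=\frac{(1+\beta)^2}{4\beta}=\mu^4\kappa_{l+1}+\frac12+\frac\beta4\le\mu^4\kappa_{l+1}+1 .$$
Since $\mu^{4L}\le e$, this recurrence gives $\kappa_l\le e(L+1)$.

### Step 2: the cost of applying $Z_l$

Let $U_l\subseteq[m]$ be the union of the supports of the columns sampled at levels $l,\dots,L$. Then $U_{l+1}\subseteq U_l$ and $|U_l|\le\sum_{k\ge l}N_k$.

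By induction, $Z_l$ is the direct sum of a block on $U_l$ and a scalar multiple of the identity on the other coordinates. The scalar obeys the recursion of Step 1 with $1$ in place of $\widetilde M_l$, and we precompute it.

Applying the block on $U_l$ takes two applications of the block on $U_{l+1}$ and $O(N_l+|U_l|)$ further operations. Each level has its own work arrays and touches only the coordinates in $U_l$. No call is made to an empty block. So the cost $T_l$ satisfies
$$T_l\le2T_{l+1}+O\Big(\sum_{k\ge l}N_k\Big).$$
By (3),
$$T_l=O\Big(\sum_{k\ge l}2^{k-l}N_k\Big)=\tilde O(\chi(B)).$$
Applying $Z_l$ to a full vector costs an additional $O(m)$.

### Step 3: constructing $\widetilde M_l$ from $Z_{l+1}$

For independent standard Gaussian vectors $g,g'$, the vector $u=Z_{l+1}(g+2^{-l-1}Bg')$ has covariance $Z_{l+1}M_{l+1}Z_{l+1}$. By (3) and (4) at level $l+1$, this covariance lies between $\Omega(L^{-2})M_l^{-1}$ and $O(1)M_l^{-1}$. Variance estimation on the coordinates of $B^\top u$ therefore gives, in time $\tilde O(N+\chi(B))$, numbers $\hat\tau_j$ with
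$$\tau_j(2^l)\le\hat\tau_j\le O(L^2)\,\tau_j(2^l).$$

For a large constant $C$, keep column $j$ independently with probability $\pi_j=\min\{1,CL^2\log(NL/\varepsilon)\hat\tau_j\}$. Set
$$\widetilde M_l=I+4^{-l}\sum_{j\text{ kept}}\pi_j^{-1}b_jb_j^\top .$$
Its expectation is $M_l$. After conjugation by $M_l^{-1/2}$, each summand with $0<\pi_j<1$ has norm at most $\tau_j(2^l)/\pi_j\le1/(CL^2\log(NL/\varepsilon))$. The matrix Chernoff bound, with accuracy $1/(8L)$, gives the first part of (3).

Redraw the sample until $N_l\le2\sum_j\pi_j\operatorname{nnz}(b_j)$. By Markov's inequality, each draw is accepted with probability at least $1/2$. So $O(\log(L/\varepsilon))$ draws suffice, and conditioning on acceptance at most doubles the Chernoff failure probability. The definition of $\chi(B)$ now gives the second part of (3). With suitable constants, each level fails with probability at most $\varepsilon/L$.

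### Step 4: high accuracy

The operator $Y_0=Z_0/\mu$ satisfies $\Omega(1/L)M_0^{-1}\preceq Y_0\preceq M_0^{-1}$. Let $\varepsilon'=\varepsilon/(1+\|B\|_F^2)$ and
$$Z=\sum_{h=0}^{K-1}(I-Y_0M_0)^hY_0,\qquad K=O(L\log(1/\varepsilon')).$$
Then $Z$ is symmetric and $ZM_0=I-(I-Y_0M_0)^K$. Hence $(1-\varepsilon')M_0^{-1}\preceq Z\preceq M_0^{-1}$.

Since $(I+B^\top B)^{-1}=I-B^\top M_0^{-1}B$,
$$0\preceq(I-B^\top ZB)-(I+B^\top B)^{-1}\preceq\varepsilon'I\preceq\varepsilon(I+B^\top B)^{-1}.$$
Take $R=(I-B^\top ZB)/(1+\varepsilon)$. ∎

## 4. The coloring algorithm: proof of Theorem 1

Let $a_i$ be the rows of $A$. Define
$$\psi(y)=\sqrt{1-y^2},\qquad\Psi(x)=\sum_j\psi(x_j),\qquad\delta=(32\ln(24N))^{-1/2},\qquad\rho=\ln N\ge1.$$
The potential $\Psi$ is a smooth count of the uncolored variables. If $\Psi(x)\le1$, rounding each coordinate to its nearest sign changes each row sum by at most $D_1\sum_j(1-|x_j|)\le D_1$. So it suffices to reach $\Psi\le1$.

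### 4.1 One step

**Lemma 5.** Suppose we are given:

- a point $x\in[-1,1]^n$ with $\Psi:=\Psi(x)\ge1$;
- a number $\lambda\ge50D_{\lceil\Psi\rceil}$;
- a set $F\subseteq[m]$ of *protected* rows, with $|F|\le\Psi/8$.

Put $\lambda_i=\lambda/\rho$ for $i\in F$ and $\lambda_i=\lambda$ otherwise. In time $\tilde O(N)$ we can build, with high probability, a sampler that draws in time $\tilde O(N)$ a point $x'\in[-1,1]^n$ satisfying
$$\mathbb E\,\Psi(x')\le(1-\delta^2/32)\Psi,\tag{5}$$
$$\mathbb E\exp\big(\theta\langle a_i,x'-x\rangle\big)\le\exp(\theta^2\delta^2\lambda_i^2)\quad\text{for all }i\in[m],\ \theta\in\mathbb R.\tag{6}$$

*Proof.* Let $J$ be the set of columns of $A$ with at most $4N/\Psi$ nonzeros. At most $\Psi/4$ columns lie outside $J$, and their variables will not move in this step.

Put $s_j=1-x_j^2$ for $j\in J$ and $s_j=0$ otherwise. Let $S=\operatorname{diag}(s)$. Note that $\|s\|_2^2\le\Psi$.

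Call $w\in\mathbb R_{\ge0}^m$ *admissible* if $\sum_iw_i\le\Psi$. Define
$$c_i=Sa_i/\lambda_i,\qquad H(w)=\Big(I+\sum_iw_ic_ic_i^\top\Big)^{-1},\qquad\ell_i(w)=c_i^\top H(w)c_i.$$
Then $H(w)=(I+B^\top B)^{-1}$ for $B=\operatorname{diag}(\sqrt{w_i}/\lambda_i)\,A\,S$.

**Admissible weights give cheap systems.** Apply Lemma 4, with $k=\lceil\Psi\rceil$, to $B$ with its protected rows set to zero. Its effective dimension at $t=1$ is at most $2e\Psi/50<\Psi/8$. By (2),
$$\sum_iw_i\ell_i(w)=\operatorname{tr}(I-H(w))=d_1(B)\le\Psi/4.\tag{7}$$
In particular, $d_t(B)<k$ for all $t\ge1$. Applying Lemma 4 to $B$ itself now gives $d_t(B)\le\rho\Psi/(8t)$. Every column of $B$ has at most $4N/\Psi$ nonzeros, so
$$\chi(B)\le\rho N .$$
Also $\|B\|_F\le\rho N$. So Theorem 3, with inverse polynomial $\varepsilon$, provides an operator $R$ in time $\tilde O(N)$.

For independent standard Gaussian vectors $g,g'$, the vector $u=R(g+B^\top g')$ is a centered Gaussian. Its covariance $\Gamma=RH(w)^{-1}R$ satisfies
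$$0.9\,H(w)\preceq\Gamma\preceq H(w).\tag{8}$$
Variance estimation for the $\langle c_i,u\rangle$ then gives, in total time $\tilde O(N)$, numbers $\hat\ell_i(w)\in[\ell_i(w),2\ell_i(w)]$ for all $i$.

**Choosing the weights.** Start with $w^1_i=\Psi/m$. For $h=1,\dots,K=\lceil\log_2 2m\rceil$, set
$$w^{h+1}_i=w_i^h\,\hat\ell_i(w^h).$$
By (7), every $w^h$ is admissible. So is their average $\bar w=\frac1K\sum_{h=1}^Kw^h$.

For $c_i\ne0$, the function
$$1/\ell_i(w)=\min\{y^\top H(w)^{-1}y:\langle c_i,y\rangle=1\}$$
is a minimum of affine functions of $w$, and hence concave. So $\ell_i(\bar w)$ is at most the harmonic mean of the $\ell_i(w^h)$, which is at most their geometric mean. Therefore
$$\ell_i(\bar w)\le\big(w_i^{K+1}/w_i^1\big)^{1/K}\le m^{1/K}\le2.\tag{9}$$
If $c_i=0$, then $\ell_i(\bar w)=0$.

**The step.** Draw $u$ as in (8) for the weights $\bar w$. Let $\mathcal G$ be the event $\delta\|u\|_\infty\le1/4$, and put
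$$x'=x+\delta\,\mathbf 1_{\mathcal G}\,Su .$$
Since $s_j\le2(1-|x_j|)$, the point $x'$ lies in the cube. The increment $x'-x$ has a symmetric distribution.

By (8) and (9), $\langle a_i,Su\rangle$ has variance at most $2\lambda_i^2$. By symmetry,
$$\mathbb E\,e^{\theta\langle a_i,x'-x\rangle}=\mathbb E\cosh\big(\theta\langle a_i,x'-x\rangle\big)\le\mathbb E\cosh\big(\theta\delta\langle a_i,Su\rangle\big)\le e^{\theta^2\delta^2\lambda_i^2}.$$
This proves (6).

For (5), consider $j$ with $s_j>0$. If $|y-x_j|\le s_j/4$, then $1-y^2\le\frac32s_j$, so $\psi''(y)=-(1-y^2)^{-3/2}\le-\frac12s_j^{-3/2}$. Thus, for $|z|\le1/4$,
$$\psi(x_j+s_jz)\le\psi(x_j)+\psi'(x_j)s_jz-\tfrac14\psi(x_j)z^2 .$$

Since $\Gamma\preceq I$, we have $\Pr[\mathcal G^c]\le2ne^{-1/(32\delta^2)}\le1/12$. Cauchy–Schwarz and $\mathbb Eu_j^4=3\Gamma_{jj}^2$ then give $\mathbb E[u_j^2\mathbf 1_{\mathcal G}]\ge\Gamma_{jj}/2\ge H(\bar w)_{jj}/4$. The linear terms have mean zero, so
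$$\mathbb E\,\Psi(x')\le\Psi-\frac{\delta^2}{16}\sum_{j\in J}\psi(x_j)H(\bar w)_{jj}.$$
Both $\psi(x_j)$ and $H(\bar w)_{jj}$ lie in $[0,1]$. By (7), the last sum is at least
$$\Psi-(n-|J|)-\operatorname{tr}(I-H(\bar w))\ge\Psi/2.$$
This proves (5). ∎

### 4.2 Iterating the step

We take only polylogarithmically many steps. In the analysis, replace any failed construction in Lemma 5 by a correct sampler. This changes the process with polynomially small probability, which we ignore from now on.

Lemma 5 has two consequences. First, suppose a run starts with potential at most $\Psi_0$ and stops as soon as the potential is at most $\Psi_1$. It may also abort earlier. By (5) and Markov's inequality,
$$\Pr[\text{still running after $T$ steps}]\le(\Psi_0/\Psi_1)\,e^{-T\delta^2/32}.\tag{10}$$

Second, fix a row $i$ and select at most $T$ steps in which $\lambda_i\le\lambda'$, deciding on each step before it is sampled. Let $X_t$ be the partial sums of the increments of row $i$ over the selected steps. By (6) and the maximal inequality for nonnegative supermartingales,
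$$\Pr\big[\max_t|X_t|\ge z\big]\le2\exp\Big(-\frac{z^2}{4T\delta^2\lambda'^2}\Big).\tag{11}$$

We use three kinds of runs. The *error* of a run is $\|A(x^{\rm end}-x^{\rm start})\|_\infty$. A run whose target already holds does nothing. For now, assume that a suitable $\lambda$ is known.

**Run I: reach $\Psi\le8m$.** Take $\lambda\in[50D,100D]$ and protect all rows, which is allowed while $\Psi>8m$. Use at most $\lceil32\delta^{-2}\ln(10n)\rceil$ steps. By (10), (11) and a union bound over the rows, with probability at least $1/2$ the run reaches its target with error
$$O\big((\lambda/\rho)\sqrt{\log(2n)\log(2m)}\big)=O(D).$$
Since $\Psi\le n$ always holds, we then have $\Psi\le8r$.

**Run II: from $\Psi\le8r$ to $\Psi\le1$.** Take $\lambda\in[50D,100D]$ and protect no rows. Use at most $\lceil32\delta^{-2}\ln(80r)\rceil$ steps. In the same way, with probability at least $1/2$ the run reaches its target with error $O(D\sqrt{\log(2r)\log(2m)})$.

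**Run III($k$), for $k\ge2$: from $\Psi\le k$ to $\Psi\le k/2$.** Take $\lambda\in[50D_{16k},100D_{16k}]$. Use at most $T=\lceil32\delta^{-2}\ln20\rceil$ steps, so that $T\delta^2\le100$. Protect a row permanently once its displacement from the start of the run reaches, in absolute value,
$$z=20\lambda\sqrt{\ln(2+320m/k)}.$$
Abort if $\Psi>10k$ or $|F|>k/16$. While the run continues, the hypotheses of Lemma 5 hold.

For a large constant $C$, each of the following events has probability at most $1/10$.

1. The run is still going after $T$ steps. This follows from (10).
2. The potential exceeds $10k$. This follows because $\Psi$ is a nonnegative supermartingale.
3. More than $k/16$ rows become protected. By (11), the expected number of protected rows is at most $k/160$.
4. Some single step changes some row by more than $C\lambda$. Apply (11) to each step and each row, using $\delta^2\log(2mT)=O(1)$.
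5. Some row moves by more than $C\lambda$ after it is protected. Apply (11) with $\lambda'=\lambda/\rho$ and take a union bound.

So with probability at least $1/2$, the run reaches its target with error at most
$$z+2C\lambda=O\big(D_{16k}\sqrt{\log(2+m/k)}\big).$$

**Removing the knowledge of $\lambda$.** The value $D_1=\max|a_{ij}|$ is known, and $D_1\le D_k\le\sqrt r\,D_1$ for all $k$. So for each run, one of the values $50\cdot2^hD_1$ with $0\le h\le\lceil\log_2r\rceil$ is suitable.

Try each value $O(\log N)$ times, and abandon any attempt that exceeds its $\tilde O(N)$ time bound. Every attempt stays in the cube, whatever $\lambda$ is. Among the attempts that reach the target, keep the one with the smallest error. Both the target and the error can be checked in time $O(N)$. Each run now meets its error bound with high probability, in worst-case time $\tilde O(N)$.

**Conclusion.** Run I, Run II and the final rounding give (a).

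For (b), let $K$ be the least power of two with $K\ge r$. After Run I, perform Run III($k$) for $k=8K,4K,\dots,2$, and then round. If $16k\le K$, the error of Run III($k$) is within a constant factor of the term of (b) indexed by $16k$. The remaining $O(1)$ runs, Run I and the rounding are each bounded by a constant times the term indexed by $K$. This gives (b).

Return the better of the two colorings. ∎

## 5. Estimating the norms: proof of Theorem 2

Delete zero rows and columns, and assume that $\varepsilon$ is below a small constant. Call a computation *fast* if it takes time $N\operatorname{poly}(\log N,1/\varepsilon)$. All subroutines are run with failure probability $(\varepsilon/N)^c$ for a large constant $c$.

Let $f$ be either of the two norms. **It suffices to estimate $f(A)$ within additive error $O(\varepsilon)$ under the promise $f(A)\le1$.** Indeed, after rescaling $A$ and $\varepsilon$, such a routine turns any upper bound $U\ge f(A)$ into an upper bound $U'\le f(A)+\varepsilon U$. Start from $U=\sum|a_{ij}|$, which lies in $[f(A),Nf(A)]$. After $O(\log N)$ repetitions, $U\le(1+O(\varepsilon))f(A)$.

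We regularize each column according to its number of nonzeros. Let $\nu_j$ be that number for column $j$ of $A$, and put
$$V=\operatorname{diag}(\nu_j/\operatorname{nnz}(A)),\qquad J_s=\{j:s\le\nu_j<2s\}\quad(s=1,2,4,\dots).$$
Then $\operatorname{tr}V=1$ and $|J_s|\le N/s$, and $V_{jj}\ge s/N$ for $j\in J_s$. If $B$ is obtained from $A$ by scaling rows and columns, then (1) gives
$$\chi(B)\le\sum_s s\,\|B_{J_s}\|_*.\tag{12}$$

### 5.1 Square roots from linear systems

The following reduction is standard.

**Lemma 6.** Let $aI\preceq E\preceq bI$, where $a,b>0$ are known and $b/a\le\operatorname{poly}(N/\varepsilon)$. Suppose that multiplication by $E$ is fast. Suppose also that for every $t>0$ there is a fast way to build and apply a symmetric operator that approximates $(E+tI)^{-1}$ spectrally within a factor $1\pm\varepsilon a/b$. Then there is a fast way to sample centered Gaussian vectors $u_+$ and $u_-$ with
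$$\operatorname{Var}\langle y,u_\pm\rangle=(1\pm O(\varepsilon))\,y^\top E^{\pm1/2}y\quad\text{for all }y.$$

*Proof.* For $\theta\in\{1/4,3/4\}$ and $z\in[a,b]$,
$$z^{-\theta}=\frac1{\pi\sqrt2}\int_0^\infty\frac{t^{-\theta}}{z+t}\,dt .$$
Restrict the integral to $[\varepsilon^4a,\varepsilon^{-4}b]$, and replace it by a Riemann sum on a geometric grid of ratio $1+\varepsilon$. Each change has relative error $O(\varepsilon)$. We obtain a function $\varphi_\theta(z)=(1\pm O(\varepsilon))z^{-\theta}$ that is a positive combination of $O(\varepsilon^{-1}\log(N/\varepsilon))$ terms $(z+t)^{-1}$.

Substituting the approximate inverses gives operators $R_\theta$ with
$$\|R_\theta-\varphi_\theta(E)\|=O(\varepsilon a^{1-\theta}/b).$$
For a standard Gaussian vector $g$, take $u_-=R_{1/4}\,g$ and $u_+=ER_{3/4}\,g$. These two operators differ from $\varphi_{1/4}(E)$ and $E\varphi_{3/4}(E)$ by $O(\varepsilon b^{-1/4})$ and $O(\varepsilon a^{1/4})$, respectively. The errors are $O(\varepsilon)$ times the least eigenvalues of $E^{-1/4}$ and $E^{1/4}$, which proves the claim. ∎

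### 5.2 The nuclear norm

Assume $\|A\|_*\le1$ and put $E=A^\top A+\varepsilon^2V^2$. Then $(\varepsilon/N)^2I\preceq E\preceq2I$. The quantity $\operatorname{tr}E^{1/2}$ is the nuclear norm of $A$ stacked on top of $\varepsilon V$, so
$$\|A\|_*\le\operatorname{tr}E^{1/2}\le\|A\|_*+\varepsilon .$$

For $t>0$, let $\Lambda=\varepsilon^2V^2+tI$ and $B=A\Lambda^{-1/2}$. Then $E+tI=\Lambda^{1/2}(I+B^\top B)\Lambda^{1/2}$. On $J_s$ we have $\Lambda_{jj}^{-1/2}\le N/(\varepsilon s)$, so $\|B_{J_s}\|_*\le N/(\varepsilon s)$. By (12), $\chi(B)=O(\varepsilon^{-1}N\log N)$. Also $\|B\|_F=O(N/\varepsilon)$.

Theorem 3 therefore supplies the inverses that Lemma 6 requires. Variance estimation gives every diagonal entry of $E^{1/2}$, and hence its trace, within a factor $1\pm O(\varepsilon)$.

### 5.3 The $\gamma_2$ norm

We use a multiplicative fixed-point iteration. A related one-sided iteration appears in [DMRST]. Our convergence proof uses the matrix geometric mean.

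**Lemma 7.** Let $K$ be a power of two and let $X_1,\dots,X_K\succ0$. There is a matrix $\bar X\succ0$ such that, for all $y$,
$$y^\top\bar Xy\le\prod_h(y^\top X_hy)^{1/K}\qquad\text{and}\qquad y^\top\bar X^{-1}y\le\prod_h(y^\top X_h^{-1}y)^{1/K}.$$

*Proof.* For $K=2$, write $X_1=T^\top T$ and $X_2=T^\top\Delta T$ with $\Delta$ diagonal. Take $\bar X=T^\top\Delta^{1/2}T$. Both inequalities follow from Cauchy–Schwarz. For larger $K$, repeat this along a binary tree. ∎

We also need two elementary inequalities:
$$\|\operatorname{diag}(\alpha)A\operatorname{diag}(\beta)\|_*\le\|\alpha\|_2\|\beta\|_2\,\gamma_2(A),\tag{13}$$
$$\gamma_2(A)^2\le\max_i a_i^\top X^{-1}a_i\cdot\max_jX_{jj}\qquad(X\succ0).\tag{14}$$
The first follows by applying $\|YZ\|_*\le\|Y\|_F\|Z\|_F$ to an optimal factorization. The second follows from $A=(AX^{-1/2})X^{1/2}$.

Assume $\gamma_2(A)\le1$. Let $p\in\mathbb R^m$ and $q\in\mathbb R^n$ be positive probability vectors with all $q_j\ge\varepsilon/n$. Let $P$ and $Q$ be the corresponding diagonal matrices. Define
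$$E=Q^{1/2}(A^\top PA+\varepsilon^2V)Q^{1/2},\qquad X=Q^{-1/2}E^{1/2}Q^{-1/2},$$
$$\Phi=\operatorname{tr}E^{1/2},\qquad \xi_i=a_i^\top X^{-1}a_i,\qquad\eta_j=X_{jj}.$$
The number $\Phi$ is the nuclear norm of $P^{1/2}AQ^{1/2}$ stacked on top of $\varepsilon(VQ)^{1/2}$. By (13) and Cauchy–Schwarz,
$$\Phi\le\gamma_2(A)+\varepsilon.\tag{15}$$
Moreover,
$$\sum_ip_i\xi_i=\operatorname{tr}(A^\top PAX^{-1})\le\operatorname{tr}(EE^{-1/2})=\Phi,\qquad\sum_jq_j\eta_j=\Phi.\tag{16}$$

**These quantities can be estimated fast.** We have $\varepsilon^3N^{-2}I\preceq E\preceq2I$. For $t>0$, put $\Lambda=\varepsilon^2V+tQ^{-1}$ and $B=P^{1/2}A\Lambda^{-1/2}$. Then
$$E+tI=(Q\Lambda)^{1/2}(I+B^\top B)(Q\Lambda)^{1/2}.$$
By (13),
$$\|B_{J_s}\|_*\le\Big(\sum_{j\in J_s}\Lambda_{jj}^{-1}\Big)^{1/2}\le\Big(\frac Ns\cdot\frac N{\varepsilon^2s}\Big)^{1/2}=\frac N{\varepsilon s}.$$
As before, Theorem 3 and Lemma 6 apply. Estimating the coordinate variances of $AQ^{1/2}u_-$ and $Q^{-1/2}u_+$ gives approximations $\hat\xi_i$ and $\hat\eta_j$ within factors $1\pm O(\varepsilon)$. By (16), this also approximates $\Phi$.

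**The iteration.** Start with uniform $p^1$ and $q^1$. Let $K$ be the least power of two with $K\ge\varepsilon^{-1}\ln N$. For $h=1,\dots,K$, compute the estimates at $(p^h,q^h)$ and set
$$p_i^{h+1}=\frac{p_i^h\hat\xi_i^h}{\sum_{i'}p_{i'}^h\hat\xi_{i'}^h},\qquad q_j^{h+1}=(1-\varepsilon)\frac{q_j^h\hat\eta_j^h}{\sum_{j'}q_{j'}^h\hat\eta_{j'}^h}+\frac\varepsilon n .$$
Let $\Phi^*$ be the largest value of $\Phi$ over these $K$ rounds. By (16),
$$\xi_i^h\le(1+O(\varepsilon))\,\Phi^*\,\frac{p_i^{h+1}}{p_i^h},\qquad\eta_j^h\le(1+O(\varepsilon))\,\Phi^*\,\frac{q_j^{h+1}}{q_j^h}.$$
Multiply over $h$. The ratios telescope to at most $N$, and $N^{1/K}\le e^\varepsilon$. So for every $i$ and $j$, the geometric means of $(\xi_i^h)_h$ and $(\eta_j^h)_h$ are at most $(1+O(\varepsilon))\Phi^*$.

Apply Lemma 7 to the $K$ matrices $X$, and substitute $\bar X$ into (14). This gives $\gamma_2(A)\le(1+O(\varepsilon))\Phi^*$. The matrix $\bar X$ is used only in the analysis.

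Together with (15), we obtain $|\Phi^*-\gamma_2(A)|=O(\varepsilon)$. Output the largest of the $K$ estimates of $\Phi$. This completes the proof of Theorem 2. ∎
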